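\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}

\title{Stabilization of homoclinic loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which nondegenerate homoclinic loops can be perturbed so that their
singularity is $C^1$ robustly contained in a nontrivial chain class near the loop.
In every dimension, and for $C^r$ perturbations with $1\leq r\leq\infty$, they are
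exactly the bifocal loops with saddle index in $[1/2,2]$. It follows that,
$C^1$ generically, the chain class of such a bifocus is trivial or a homoclinic class.
\end{abstract}

\maketitle

\section{Introduction}

\noindent
Palis \cite{pa} proposed three mechanisms to account for the lack of hyperbolicity of
flows: homoclinic tangencies, heterodimensional cycles and cycles through singularities.
Each of them is destroyed by a small perturbation, whereas nonhyperbolicity can be
robust. One therefore wants to know when they can be {\em stabilized}, i.e., turned
into a robust phenomenon of the same kind. For tangencies on surfaces this is possible
in the $C^2$ topology by Newhouse \cite{ne}, while the corresponding $C^1$ mechanism
is ruled out by Moreira \cite{mo}. For heterodimensional cycles of coindex one the
problem was solved in \cite{bd2}, \cite{bdk} in the $C^1$ topology and by Li and Turaev
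\cite{lt} in higher regularity.

As for singularities, the geometric Lorenz attractor \cite{gw} shows that they can be
robustly involved in nontrivial recurrence, and it is born from certain degenerate
{\em pairs} of homoclinic loops \cite{ro}, \cite{ry}. For the most basic singular cycle,
a single nondegenerate loop, much is known about the nearby regular orbits
(see \cite{hs}). Shilnikov \cite{sh} found horseshoes near loops with nonreal leading
eigenvalues. Nonhyperbolic periodic orbits, and the role of the value $1/2$ of the
saddle index, were studied in \cite{os}. Subsidiary loops near a bifocal loop appear in
\cite{gl}, \cite{fs}, and robust heterodimensional cycles near conservative bifocal
loops in \cite{bir}. These results leave open what happens to the singularity itself.

\begin{question}\label{q}
Which homoclinic loops can be perturbed so that their singularity belongs robustly to a
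nontrivial chain class located near the loop?
\end{question}

This question is tied to the generic theory, because the connecting lemma produces loops
in every nontrivial chain class with a singularity. There one expects the following
(cf. the program in \cite{bo}, and \cite{gy}, \cite{gyz}).

\begin{conjecture}\label{conj}
For a $C^1$ generic vector field, the chain class of a singularity is either that
singularity or a homoclinic class.
\end{conjecture}

The conjecture is known for three-dimensional classes on which the tangent flow has a
dominated splitting \cite{gy}, for Lyapunov stable classes away from homoclinic
tangencies \cite{gyz} and, since the recent work \cite{lpyyz}, for sectional-hyperbolic
classes. Each of these results assumes, or obtains from the absence of tangencies, a
domination over the whole class.

Here we answer Question \ref{q} for all nondegenerate loops, in every dimension. The
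answer depends only on the leading eigenvalues. As a consequence we obtain Conjecture
\ref{conj} for an open family of singularities, with no assumption on the rest of the
class. We now give the precise statements.

Let $M$ be a closed Riemannian manifold and let $\cX^r$, $1\leq r\leq\infty$, be the
space of its $C^r$ vector fields. The flow of $X$ is written $X_t$. Let $\sigma$ be a
hyperbolic singularity of saddle type of $X$, with continuation $\sigma_Y$ for $Y$ near
$X$. Denote by $-\alpha$ the largest negative real part, and by $\beta$ the smallest
positive real part, of its eigenvalues. The eigenvalues with these real parts are called
{\em leading}, and $\alpha/\beta$ is the {\em saddle index}. They determine an invariant
splitting
$$
T_\sigma M=E^{ss}\oplus E^{l}\oplus E^{uu}
$$
into strong stable, leading and strong unstable spaces, where $E^{ss}$ and $E^{uu}$ may
be zero. We call $\sigma$ a {\em bifocus} if its leading eigenvalues are two simple
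nonreal pairs $-\alpha\pm i\omega_1$ and $\beta\pm i\omega_2$.

A {\em homoclinic loop} $\Gamma$ is the union of $\sigma$ and a regular orbit in
$W^s(\sigma)\cap W^u(\sigma)$. It is {\em nondegenerate} if it satisfies the usual
conditions of general position \cite{hs}:
\begin{itemize}
\item on each side of the imaginary axis the leading spectrum is a simple real
eigenvalue or a simple nonreal pair;
\item the regular orbit lies neither in $W^{ss}(\sigma)$ nor in $W^{uu}(\sigma)$;
\item the above splitting extends to a dominated splitting over $\Gamma$
(there is no inclination flip).
\end{itemize}

Let $U$ be a compact neighborhood of $\Gamma$. An {\em $\eps$-chain of $Y$ in $U$} is a
finite sequence of orbit segments contained in $U$, each of duration at least one and
starting $\eps$-close to the end of the previous one. We denote by $C(Y,U)$ the set of
points which, for every $\eps>0$, lie on an $\eps$-chain in $U$ from $\sigma_Y$ to
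$\sigma_Y$. This set is compact, invariant and chain transitive. For $U=M$ it is the
{\em chain class} of $\sigma_Y$.

\begin{definition}
A homoclinic loop $\Gamma$ of $X\in\cX^r$ can be {\em $C^r$ stabilized} if, for every
compact neighborhood $U$ of $\Gamma$, the field $X$ is $C^r$ approximated by elements of
a $C^1$ open set of fields $Y$ satisfying $C(Y,U)\neq\{\sigma_Y\}$.
\end{definition}

\begin{thmA}
Let $1\leq r\leq\infty$. A nondegenerate homoclinic loop $\Gamma$ of $X\in\cX^r$ can be
$C^r$ stabilized if and only if its singularity $\sigma$ is a bifocus with saddle index
in $[1/2,2]$. More precisely:
\begin{enumerate}
\item If $\sigma$ is such a bifocus then, for every compact neighborhood $U$ of
$\Gamma$, the field $X$ is $C^r$ approximated by elements of a $C^1$ open set $\cO$ such
that $C(Y,U)$ contains a hyperbolic periodic orbit for all $Y\in\cO$. The fields with a
homoclinic loop of $\sigma_Y$ in $U$ are $C^r$ dense in $\cO\cap\cX^r$. This holds for
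degenerate loops too.
\item Otherwise there is a compact neighborhood $U$ of $\Gamma$ such that
$C(Y,U)=\{\sigma_Y\}$ for all $Y$ in an open and dense subset of a $C^1$ neighborhood
of $X$.
\end{enumerate}
\end{thmA}

The first item is an analogue of Newhouse's theorem for homoclinic loops. It applies, for
instance, to every loop of a Hamiltonian or reversible saddle-focus in dimension four
(the perturbations are not required to preserve the extra structure). The second item
concerns $C^1$ robustness only, and makes no claim about sets that are merely $C^r$ open.

To prove the first item we use the boundary value approach of Shilnikov and Lin
\cite{sh}, \cite{li}. It yields a periodic orbit with a multiplier equal to one whose
strong manifolds can be connected to each other and to those of $\sigma$. Following an
idea of Bonatti and D\'{\i}az \cite{bd1}, \cite{bd2}, we then unfold this orbit into a
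blender. For the second item the main tool is the covering argument of Douady and
Oesterl\'e \cite{do}.

Recall that a {\em homoclinic class} is the closure of the transverse homoclinic points
of a hyperbolic periodic orbit, and that a property is {\em $C^1$ generic} if it holds on
a residual subset of $\cX^1$. Creating a loop with the connecting lemma and then
unfolding it, as was done for star flows in \cite{zgw}, we get the following case of
Conjecture \ref{conj}. The conjecture in general remains open.

\begin{thmB}
For a $C^1$ generic vector field, the chain class of every bifocus with saddle index in
$[1/2,2]$ is either that singularity or a homoclinic class.
\end{thmB}

\section{Proofs}

\noindent
We use two standard facts. First, a small change of the transition map between two
cross-sections along a regular orbit segment is realized, near the segment, by a small
perturbation supported in a prescribed flow box. In particular, two orbits crossing the
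box close to each other can be joined by adding a small combination of fixed smooth
fields; we call this {\em adjusting a connection}. Second, if $C(Y,U)\neq\{\sigma_Y\}$,
then $C(Y,U)$ contains regular orbits of both $W^s(\sigma_Y)$ and $W^u(\sigma_Y)$.
The letter $C$ denotes constants.

We start with item (1) of Theorem A. Fix a loop $\Gamma$ of a bifocus and a compact
neighborhood $U$ of it. The statement is invariant under time reversal, so we can suppose
$\alpha\leq\beta\leq2\alpha$. After a $C^r$ small perturbation, followed by an adjustment
of the connection, $X$ is $C^\infty$, the eigenvalues at $\sigma$ are nonresonant, and
$$
\alpha<\beta<2\alpha,\qquad \omega_1/\omega_2\notin\mathbb Q .
$$
By Sternberg's theorem \cite{st} the flow is $(e^{tA}x,e^{tB}y)$ in smooth coordinates
$(x,y)\in\R^m\times\R^u$ on a box $V\subset U$, where $e^{tA}$ contracts and $e^{tB}$
expands. We identify the leading planes in $\R^m$ and $\R^u$ with $\C$, so that $A$ and
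$B$ act on them as $-\alpha+i\omega_1$ and $\beta+i\omega_2$. The leading components of
$x$ and $y$ are written $x^l$ and $y^l$.

Take points $(0,b)$ and $(a,0)$ of $\Gamma$ inside $V$ and cross-sections
$\{(x,b+v)\}$ and $\{(a+\xi,y)\}$ through them. Here $v$ and $\xi$ range over hyperplanes
transverse to $Bb$ and $Aa$. Let $G(x,v)=(\xi,y)$ be the transition map along $\Gamma$.
After another perturbation, $a^l\neq0$, $b^l\neq0$ and $\partial y/\partial v$ is
injective at $0$. The graph of $G$ then projects diffeomorphically onto a hypersurface of
the $(x,y)$-space, so near $0$ it is given by
$$
H(x,y)=0,\qquad(\xi,v)=\Psi(x,y),
$$
where $H$ and $\Psi=(\Psi_1,\Psi_2)$ are smooth and vanish at $0$. Write
$DH(0)(x,y)=\ell(y)-k(x)$. Since $DG(0)$ can be perturbed freely, we can assume that $k$
and $\ell$ do not vanish identically on the leading planes.

Choose $\hat x,\hat y\in\C$ with $|\hat x|=|a^l|$, $|\hat y|=|b^l|$ and $k(A\hat x)=0$,
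and put
$$
\hat\xi=D\Psi_1(0)(A\hat x,0),\qquad
c_1=-\ell(B\hat y),\qquad c_2=\tfrac12k(A^2\hat x),\qquad
c_3=-k\big(\hat x\,\hat\xi^{\,l}/a^l\big).
$$
We have $c_2\neq0$ because $A\hat x$ and $A^2\hat x$ span $\C$. Also, $c_3=0$ only if
$\hat\xi^{\,l}$ is a real multiple of $Aa^l$, which we exclude by perturbing the
$\xi$-component of $DG(0)$. Changing $H$ to $-H$ changes the sign of $c_3$. Changing
$\hat x$ to $-\hat x$ changes the sign of $c_2$ and keeps $c_3$. Hence we can arrange that
$$
c_1>0,\qquad c_2>0,\qquad c_3>0 .
$$

We first create three more loops, which will serve as independent parameters (cf.
\cite{gl} for such subsidiary loops). Let $R_\eps$ be the linear map of $\R^m$ that
rotates $x^l$ by the angle $\eps$ and fixes the other components.

\begin{lemma}\label{loops}
There are fields arbitrarily $C^\infty$ close to $X$ and equal to $X$ on $V$ which keep
the loop $\Gamma$, with transition map $G\circ R_\eps$, and have three other loops
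$\Gamma_1,\Gamma_2,\Gamma_3$ in the interior of $U$. Each $\Gamma_i$ passes through points
$(0,b+\bar v)$ and $(a+\bar\xi,0)$ with
\begin{equation}\label{bar}
\bar\xi=\theta(\hat\xi+o(1)),\qquad|\bar v|\leq\theta .
\end{equation}
Here $\theta=\theta_i>0$, $\eps$ and the term $o(1)$ are as small as we wish.
\end{lemma}

\begin{proof}
For large $T$ and small $\eps$ the equations
$$
x=e^{TA}(a+\xi),\quad y=e^{-TB}(b+v),\quad \xi=\Psi_1(0,y),\quad v=\Psi_2(R_\eps x,0)
$$
have a unique small solution, continuous in $(T,\eps)$, by the contraction principle. It
gives a loop that follows $\Gamma$ twice, for the transition map $G\circ R_\eps$, as soon
as $H(0,y)=H(R_\eps x,0)=0$.

Since $\omega_1/\omega_2$ is irrational, there is a sequence $T_0\to\infty$ along which
$e^{i\omega_1T_0}a^l$ tends to a positive multiple of $A\hat x$ and $e^{-i\omega_2T_0}b^l$
tends to a vector of $\ker\ell$. For $T=T_0+t$ with $t$ bounded, the map
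$$
(t,\eps)\mapsto\big(e^{\beta T}H(0,y),\,e^{\alpha T}H(R_\eps x,0)\big)
$$
converges uniformly to $(A_1\sin\omega_2t,\,A_2\sin(\omega_1t+\eps))$, where
$A_1A_2\neq0$. The limit has a nondegenerate zero at the origin, so the map has zeros
tending to the origin. For the resulting loop $\bar\xi=\Psi_1(R_\eps x,0)$ and
$\bar v=\Psi_2(0,y)$. Moreover $R_\eps x=\theta(A\hat x+o(1))$ with $\theta$ of the order
of $e^{-\alpha T}$, and $y=O(e^{-\beta T})$. This gives (\ref{bar}).

We apply the construction three times. Each time the change of the transition map is
realized in a flow box around a piece of $\Gamma$ which misses $V$ and the loops
$\Gamma_i$ already built. The box is fixed before $T_0$ is chosen.
\end{proof}

Replace $X$ by one of these fields, keeping the notation $H,\Psi,k,\hat x$ for the new
transition map. For small $\mu$ the equations $H=\mu$, $(\xi,v)=\Psi(x,y)$ define a map
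close to it. We realize this map near $0$ by a field $X^\mu$ which tends to $X$ as
$\mu\to0$. The perturbation is supported in a flow box missing $V$ and the $\Gamma_i$.

Consider an orbit of $X^\mu$ that goes from $(a+\xi_j,y_j)$ to $(x_j,b+v_j)$ inside $V$
in time $T+t_j$, and then follows $\Gamma$ to $(a+\xi_{j+1},y_{j+1})$. Such orbits are
the solutions of
\begin{gather}
x_j=e^{(T+t_j)A}(a+\xi_j),\quad y_j=e^{-(T+t_j)B}(b+v_j),\quad
(\xi_{j+1},v_j)=\Psi(x_j,y_{j+1}),\label{lin}\\
H(x_j,y_{j+1})=\mu .\label{bif}
\end{gather}
Put $\kappa=e^{-\alpha T}$ and $\nu=e^{-(\beta-\alpha)T}$, so that
$e^{-\beta T}=\kappa\nu$. The hypothesis $\alpha<\beta<2\alpha$ says exactly that
$$
\nu\to0\quad\mbox{and}\quad\kappa/\nu\to0\qquad\mbox{as }T\to\infty .
$$
In the next two lemmas the constants do not depend on $j,T,\theta,\eps$. The symbol $o(1)$
denotes a quantity which becomes small, uniformly in $j$, when we first take the
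quantities in Lemma \ref{loops} small and then $T$ large.

\begin{lemma}\label{neutral}
For a sequence $T\to\infty$ there are $\mu\to0$ and periodic orbits $\gamma$ of $X^\mu$,
given by constant solutions $(x_*,y_*,\xi_*,v_*)$ of (\ref{lin}), (\ref{bif}) with
$t_j=0$, such that
\begin{equation}\label{star}
x_*=\kappa(\hat x+o(1)),\quad y_*=\kappa\nu(\hat y+o(1)),\quad
k(Ax_*)=\kappa\nu(c_1+o(1)).
\end{equation}
The Poincar\'e map of $\gamma$ has the simple multiplier $1$, together with $m-1$
multipliers inside and $u-1$ multipliers outside the unit circle.
\end{lemma}

\begin{proof}
For every large $T$, system (\ref{lin}) with $t_j=0$ has a unique small constant
solution. It is smooth in $T$, and $\xi_*$, $v_*$ and their derivatives are $O(\kappa)$.
It is a periodic orbit for $\mu=\mu(T):=H(x_*,y_*)$, and
$$
\mu'(T)=-\ell(By_*)-k(Ax_*)+O(\kappa^2).
$$
Thus $\mu'(T)/\kappa=-k(Ae^{i\omega_1T}a^l)+o(1)$ changes sign near every large $T$ with
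$e^{i\omega_1T}a^l=\hat x$. Since $\omega_1/\omega_2$ is irrational, we can select zeros of
$\mu'$ for which, in addition, $e^{-i\omega_2T}b^l\to\hat y$. As
$\kappa^2=o(\kappa\nu)$, they satisfy (\ref{star}). At a zero of $\mu'$ the tangent to
the curve of fixed points is an eigenvector with multiplier $1$.

Now use $(\xi,t,v)$ as coordinates on the cross-section. A vector
$(\dot\xi,\dot t,\dot v)$ is an eigenvector with multiplier $z$ if and only if
$$
z\dot\xi-D\Psi_1(\dot x,z\dot y)=0,\qquad DH(\dot x,z\dot y)=0,\qquad
\dot v-D\Psi_2(\dot x,z\dot y)=0,
$$
where $\dot x=\dot tAx_*+e^{TA}\dot\xi$ and $\dot y=-\dot tBy_*+e^{-TB}\dot v$. This system
is affine in $z$, and its determinant is a nonzero multiple of the characteristic
polynomial. For $|z|\leq2$ its diagonal blocks are
$$
zI+O(\kappa),\qquad\kappa\nu\big(c_1(z-1)+o(1)\big),\qquad I+O(\kappa),
$$
and the other blocks are $O(\kappa)$. Using $\kappa^2=o(\kappa\nu)$ again, the
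determinant is $\kappa\nu\,(c_1z^{m-1}(z-1)+o(1))$. By Rouch\'e's theorem there are $m-1$
multipliers in $|z|<1/2$ and exactly one more in $|z|\leq2$. The section has dimension
$m+u-1$, so the lemma follows.
\end{proof}

Let $W^{ss}(\gamma)$ and $W^{uu}(\gamma)$ be the strong manifolds of $\gamma$. They consist
of the orbits converging exponentially to $\gamma$ in the future and in the past. The
main point is that they reach the loops $\Gamma_i$, which are fixed while $T\to\infty$.

We shall use the Poincar\'e--Miranda theorem in the following form. Let $E_j$ be
continuous functions on a countable product of compact intervals, and suppose that $E_j$
has opposite strict signs on the two faces of the $j$-th factor. Then the $E_j$ have a
common zero. To see it, make $E_j$ positive on the upper face and apply the
Schauder--Tychonoff theorem to $s_j\mapsto s_j-E_j(s)$, truncated to the $j$-th interval.

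\begin{lemma}\label{reach}
Let $\bar\xi,\bar v$ satisfy (\ref{bar}). For large $T$ as in Lemma \ref{neutral},
$W^{ss}(\gamma)$ contains a point $(a+\bar\xi,y)$ and $W^{uu}(\gamma)$ contains a point
$(x,b+\bar v)$, with $x,y=O(\kappa)$. As $T\to\infty$, the forward orbit of the first
point and the backward orbit of the second accumulate only on $\Gamma\cup V$.
\end{lemma}

\begin{proof}
Let $\Delta x_j=x_j-x_*$, and similarly for the other variables. If $|t_j|\leq1$ for all
$j$, then (\ref{lin}) gives
\begin{equation}\label{delta}
\begin{gathered}
|\Delta x_j|\leq C\kappa(|t_j|+|\Delta\xi_j|),\qquad
|\Delta y_j|\leq C\kappa\nu(|t_j|+|\Delta v_j|),\\
|\Delta\xi_{j+1}|+|\Delta v_j|\leq C(|\Delta x_j|+|\Delta y_{j+1}|).
\end{gathered}
\end{equation}
For given $(t_j)$, system (\ref{lin}) is a fixed point equation for the sequence
$(\xi_{j+1},v_j)$, with Lipschitz constant $O(\kappa)$ in the supremum norm. Its solution
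is $O(\kappa)$ and depends continuously on $(t_j)$ in the product topology. It remains to
make $E_j=(\mu-H(x_j,y_{j+1}))/\kappa$ vanish. Note that
\begin{equation}\label{E}
\kappa E_j=k(\Delta x_j)-\ell(\Delta y_{j+1})
+O\big(\kappa(|\Delta x_j|+|\Delta y_{j+1}|)\big),
\end{equation}
where
$$
\Delta x_j=(e^{t_jA}-I)x_*+e^{(T+t_j)A}\Delta\xi_j,\qquad
\Delta y_j=(e^{-t_jB}-I)y_*+e^{-(T+t_j)B}\Delta v_j .
$$

For $W^{ss}(\gamma)$ take $j\geq1$ and $\xi_1=\bar\xi$, and use as variables
$$
t_1\in[\theta^{2/3},\theta^{1/3}],\qquad
t_j/t_{j-1}\in[\kappa\theta^{-1/4},1/4]\quad(j\geq2).
$$
Fix a large constant $C_1$. The bounds $|\Delta\xi_{j+1}|,|\Delta v_j|\leq C_1\kappa t_j$,
$j\geq1$, imply that $\Delta\xi_j$ and $\Delta v_j$ are $o(t_j)$; for $\Delta\xi_1$ this
follows from $\Delta\xi_1=O(\theta)$. By (\ref{delta}) these bounds are preserved by the
contraction, so they hold for the solution. Consequently
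$$
\Delta x_j=\kappa t_j(A\hat x+o(1)),\quad
\Delta y_j=\kappa\nu t_j(-B\hat y+o(1)),\quad
\Delta\xi_j=\kappa t_{j-1}(\hat\xi+o(1)).
$$
By (\ref{bar}) the last formula also holds for $j=1$ if we set $t_0=\theta/\kappa$.
Substituting in (\ref{E}) and using (\ref{star}) and $\kappa=o(\nu)$, we get
$$
E_j=(c_1+o(1))\nu t_j-(c_1+o(1))\nu t_{j+1}+(c_2+o(1))t_j^2-(c_3+o(1))\kappa t_{j-1}.
$$
The first two terms add up to a number between $c_1\nu t_j/2$ and $2c_1\nu t_j$.
Since $\kappa t_0=\theta$, the function $E_1$ is negative for $t_1=\theta^{2/3}$ and
positive for $t_1=\theta^{1/3}$. For $j\geq2$, on the lower and the upper face
respectively,
$$
E_j/t_j\leq C\nu+C\theta^{1/3}-c_3\theta^{1/4}/2<0,\qquad
E_j/t_j\geq c_1\nu/2-C\kappa>0 .
$$
So the $E_j$ have a common zero. As $t_j\leq4^{1-j}$, the corresponding orbit converges
exponentially to $\gamma$. It starts at $(a+\bar\xi,y_1)$.

For $W^{uu}(\gamma)$ take $j\leq0$ and $v_0=\bar v$, the equations being $E_j=0$ for
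$j\leq-1$. The variables are $t_j\in[-d_j,d_j]$, where $d_0=\sqrt\theta$ and
$d_j=4^j\nu\sqrt\theta$ for $j\leq-1$. Since $\nu d_{j+1}\leq4d_j$, the bounds
$|\Delta\xi_{j+1}|,|\Delta v_j|\leq C_1\kappa d_j$, $j\leq-1$, are preserved by the
contraction. Moreover $\Delta v_0=o(d_0)$, and $d_j^2=o(\nu d_j)$ for $j\leq-1$. Hence
(\ref{E}) gives
$$
E_j=c_1\nu(t_j-t_{j+1})+o(\nu d_{j+1}).
$$
As $d_j\leq d_{j+1}/4$, this has opposite signs on the faces $t_{j+1}=\pm d_{j+1}$. A
common zero gives an orbit in $W^{uu}(\gamma)$ through $(x_0,b+\bar v)$.

In both cases every passage outside $V$ is $O(\kappa)$-close to $\Gamma$, which proves the
last assertion.
\end{proof}

The next proposition makes the resulting configuration robust.

\begin{proposition}\label{blender}
Let $Z$ be a $C^\infty$ field with a hyperbolic singularity $\sigma$ of stable dimension
$m\geq2$ and unstable dimension $u\geq2$, and with a periodic orbit $\gamma$ whose
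multipliers are as in Lemma \ref{neutral}. Suppose that there are orbits
$$
O_1\subset W^u(\sigma)\cap W^{ss}(\gamma),\quad
O_2\subset \big(W^{uu}(\gamma)\cap W^{ss}(\gamma)\big)\setminus\gamma,\quad
O_3\subset W^{uu}(\gamma)\cap W^s(\sigma)
$$
whose closures lie in the interior of $U$. Then $Z$ is $C^\infty$ approximated by elements
of a $C^1$ open set $\cO$ with the properties in item (1) of Theorem A.
\end{proposition}

\begin{proof}
Since $\cO$ is to be open, it suffices to approximate $Z$ in the $C^l$ topology for every
finite $l$. Perturb the hyperbolic multipliers so that they are simple and the logarithms
of their moduli, one for each real multiplier or conjugate pair, are rationally
independent. Then adjust the three connections. By Takens' theorem \cite{ta} there are
coordinates $(c,x,y)\in\R\times\R^{m-1}\times\R^{u-1}$, of any prescribed finite class, in
which the Poincar\'e map of $\gamma$ is
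$$
(c,x,y)\mapsto(g(c),S(c)x,R(c)y),\qquad g(c)=c+O(c^2),
$$
with $\|S(c)\|,\|R(c)^{-1}\|\leq\chi<1$. We take the section so small that the $O_i$ meet
it only in the local strong manifolds. We scale the coordinates so that they are defined
for $|x|,|y|\leq2$. Perturbing the derivative along the $O_i$, we obtain the following
properties, with $|x_i|,|y_i|<1$.
\begin{itemize}
\item Near a point $(0,x_1,0)\in O_1$, the manifold $W^u(\sigma)$ cuts the section in a
disc $D$ which is a graph over $y$.
\item The transition $Q(c,x,y)=(\bar c,\bar x,\bar y)$ along $O_2$, from $(0,0,y_2)$ to
$(0,x_2,0)$, has $\partial\bar y/\partial y$ invertible. So $(\bar c,\bar x,y)$ is a
function of $(c,x,\bar y)$, and $\bar c=a_0c+O(|x|+|\bar y|+c^2)$ with $a_0\neq0$.
\item $W^s(\sigma)$ is transverse to $\{x=0\}$ at a point $(0,0,y_3)\in O_3$.
\end{itemize}

Fix $L=4+8/|a_0|$ and $\tau=3/2-a_0L$. For small $\eta>0$ put $\lambda=1+\eta$,
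$w=\eta^3$ and $N=\lceil\eta^{-1/2}\rceil$. Change the Poincar\'e map to
$$
P(c,x,y)=(\lambda g(c),S(c)x,R(c)y)
$$
by a perturbation that leaves the points of $\{c=0\}$ in place. Then translate the image
of $Q$ by $\tau w$, and the disc $D$ by $3w/2$, in the direction of $c$. These
perturbations tend to zero with $\eta$. The orbit $\gamma$ is now hyperbolic, and
$W^u(\gamma)$ meets $W^s(\sigma)$ transversally along $O_3$.

Use the coordinate $\zeta=c/w$ and the box
$\mathcal B=[-1,4]\times\{|x|\leq1\}\times\{|y|\leq1\}$, with the maximum norm. Consider the
finitely many maps
$$
F_n=P^N\circ Q\circ P^n,\qquad L/2\leq\lambda^n\leq2L .
$$
Here $N\leq n\leq C/\eta$. For $c=O(w)$ and $j\leq C/\eta$, the $j$-th iterate of
$\lambda g$ has derivative $\lambda^j(1+O(w/\eta))$. For $j\geq N$, the products of $j$
matrices $S$, or of $j$ matrices $R^{-1}$, along such an orbit are $O(j\chi^j)=o(w)$, and
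so are their derivatives in $c$. Finally $\lambda^N\to1$. It follows that a part of the
graph of $F_n(\zeta,x,y)=(\bar\zeta,\bar x,\bar y)$ is given, for
$(\bar\zeta,x,\bar y)$ in a neighborhood of $\mathcal B$, by
\begin{equation}\label{cross}
(\zeta,\bar x,y)=H_n(\bar\zeta,x,\bar y)
=\Big(\frac L{\lambda^n}+\frac{\bar\zeta-3/2}{a_0\lambda^n},\,0,\,0\Big)+o(1).
\end{equation}
The error tends to zero in the $C^1$ norm as $\eta\to0$, uniformly in $n$. Since
$|a_0|\lambda^n\geq4$, the map $H_n$ sends $\mathcal B$ into itself and has Lipschitz
constant at most $1/2$.

Call {\em admissible} a graph $(\zeta,x)=f(y)$, $|y|\leq1$, contained in
$\mathcal B\cap\{1\leq\zeta\leq2\}$ and with Lipschitz constant at most one. The disc
$P^N(D)$ contains a graph that is $C^1$ close to $(\zeta,x)=(3/2,0)$. Fix a small $\eta$
and let $\cO$ be a small $C^1$ neighborhood of the field just built. For $Y\in\cO$ the
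following persist: the form (\ref{cross}) with a small error, an admissible graph in
$W^u(\sigma_Y)$, and the transverse orbit from $\gamma_Y$ to $\sigma_Y$. Also,
$W^s_{loc}(\gamma_Y)$ is a graph $(\zeta,y)=h(x)$, $|x|\leq1$, with $h$ small in the $C^1$
norm.

Given an admissible graph with $f(0)=(\zeta_0,x_0)$, choose $n$ with
$L\leq\lambda^n\zeta_0<\lambda L$. By (\ref{cross}), the condition $(\zeta,x)=f(y)$ reads
$$
\bar\zeta=3/2+a_0(\lambda^n\zeta_0-L)+o(1),\qquad x=x_0+o(1),
$$
where the errors are small and have small Lipschitz constants in $(\bar\zeta,x,\bar y)$.
For each $\bar y$ this has a unique solution. As $\lambda^n\zeta_0-L=O(\eta)$, the image of
the graph under $F_n$ contains an admissible graph. Iterating and taking a nested
intersection, we find $p_0\in W^u(\sigma_Y)$ and points
$p_{j+1}=F_{n_j}(p_j)\in\mathcal B$, $j\geq0$, related by (\ref{cross}).

For each $J$ there are points $q_0,\dots,q_J\in\mathcal B$, related by the same maps
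$H_{n_j}$, such that $q_0$ has the $x$-coordinate of $p_0$ and $q_J$ lies on the graph of
$h$. Indeed, these conditions form a fixed point equation for a contraction of
$\mathcal B^{J+1}$. The distances $e_j=|p_j-q_j|$ satisfy $e_0\leq e_1/2$ and
$e_j\leq\max(e_{j-1},e_{j+1})/2$ for $0<j<J$. By induction $e_j\leq e_{j+1}/2$, so
$e_0\leq5\cdot2^{-J}$. Thus $p_0$ is a limit of points of $W^s(\gamma_Y)$ whose forward
orbits stay close to $\gamma\cup O_2$. Together with the orbit from $\gamma_Y$ to
$\sigma_Y$, this gives $\gamma_Y\subset C(Y,U)$.

By the inclination lemma, $p_0$ is also a limit of points of $W^s(\sigma_Y)$ whose forward
orbits stay close to the compact set $\gamma\cup O_2\cup O_3\cup\{\sigma\}$. These orbits
avoid a small flow box around a piece of $O_1$, chosen in advance. Adjusting the
connection in that box produces a homoclinic loop in $U$ by a $C^\infty$ small
perturbation of $Y$. The union of the sets $\cO$ so obtained is the required set.
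\end{proof}

We turn to item (2). From now on $\Gamma$ is a nondegenerate loop of $X\in\cX^1$. Put
$E=E^{ss}\oplus E^l$ and $F=E^{uu}$ over $\Gamma$, and extend these bundles continuously
to a neighborhood. Let $\cC_s$ be the cone of the vectors with $|v_F|\geq s|v_E|$. Given
$\rho>0$, a pair of points $(p,q)$ is called {\em vertical} if $0<d(p,q)\leq\rho$ and its
{\em secant} $\exp_p^{-1}q$ lies in $\cC_1$. If $F=0$ there are no vertical pairs. The next
lemma takes the place of a center manifold reduction.

\begin{lemma}\label{vertical}
For every large $T$ there are $\rho>0$, a compact neighborhood $U$ of $\Gamma$ and a $C^1$
neighborhood $\cU$ of $X$ with the following property. If $Y\in\cU$, $f=Y_T$, the pair
$(p,q)$ is vertical and $p,q,f(p),f(q)\in U$, then $(f(p),f(q))$ is vertical and
$d(f(p),f(q))\geq2d(p,q)$. Also, $Df$ preserves $\cC_1$ over $U\cap f^{-1}(U)$.
\end{lemma}

\begin{proof}
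The field $X$ is tangent to $E$ on $\Gamma$. Otherwise, by domination, its direction would
tend to $E^{uu}$ along an orbit of $W^s(\sigma)$.

We claim that short secants of $\Gamma$ are almost tangent to $E$. This is clear away from
$\sigma$. In a chart centered at $\sigma$, the two ends of $\Gamma$ are asymptotically
tangent to the leading stable and the leading unstable space. So the claim holds for pairs
with $|p-q|$ comparable to $|p|+|q|$. If $|p-q|=o(|p|+|q|)$, then $q=X_t(p)$ with $t\to0$,
and the secant is asymptotic to the direction of $X(p)$. This proves the claim.

The only invariant measure on $\Gamma$ is the Dirac mass at $\sigma$, so $F$ is uniformly
expanded. Hence, for large $T$, the derivative $DX_T$ over $\Gamma$ maps each $\cC_s$ into
$\cC_{3s}$ and expands the vectors of $\cC_1$ by a factor $3$. Let $K$ be a Lipschitz
constant for the maps $Y_T$. Choose $\rho$ so small that no pair of distinct points of
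$\Gamma$ at distance at most $K\rho$ has its secant in $\cC_1$. If $\rho,U,\cU$ are small,
then $f$ sends a vertical pair to a pair with secant in $\cC_1$, at distance between
$2d(p,q)$ and $K\rho$. By compactness, for small $U$ no pair in $U$ with secant in $\cC_1$
is at a distance in $[\rho,K\rho]$. So the image pair is vertical.
\end{proof}

\begin{proposition}\label{dissip}
If $\sigma$ is a bifocus with $\alpha>2\beta$, then there are neighborhoods $U$ of
$\Gamma$ and $\cU$ of $X$ such that $C(Y,U)=\{\sigma_Y\}$ for a $C^1$ dense set of
$Y\in\cU$.
\end{proposition}

\begin{proof}
Let $a_1\geq a_2\geq a_3\geq\cdots$ be the singular values of $DX_T|E$ at a point of
$\Gamma$. The three largest exponents of $E$ at $\sigma$ add up to $2\beta-\alpha<0$. Since
$\Gamma$ carries no other invariant measure, $a_1a_2a_3\to0$ uniformly as $T\to\infty$.
Fix a large $T$ and take $\rho,U,\cU$ from Lemma \ref{vertical}. We shall shrink $U$ and
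$\cU$ once more below, independently of $Y$.

Let $Y\in\cU$ be linear in a chart around its singularity; such fields are $C^1$ dense. We
keep the notation $\sigma,\alpha,\beta,\omega_2$ for $Y$, so that $\alpha>2\beta$. Take
linear coordinates $(x,w,y)$, where $x$ is stable, $w\in\C$ is leading unstable and $y$ is
strong unstable. Choose the norms so that $|x(t)|\leq e^{-\alpha t}|x(0)|$ for $t\geq0$.
Let $V\subset U$ be a very small box in this chart. After a homothety, we can suppose that
$V$ is as large as we wish in the coordinates. Put $f=Y_T$, $\Pi=V\cap\{y=0\}$ and
$$
K_n=\{p:\ f^j(p)\in U\mbox{ for }0\leq j\leq n,\ f^n(p)\in\Pi\}.
$$
Then $\sigma\in K_n$ and $f(K_n)\subset K_{n-1}$. The set $\Pi$ contains no vertical pair,
so neither does $K_n$, by Lemma \ref{vertical}. In particular,
\begin{equation}\label{graph}
K_n\cap V\mbox{ lies in a graph $y=y(x,w)$ through $0$ with Lipschitz constant }C_0,
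\end{equation}
where $C_0$ depends neither on $n$ nor on the homothety.

We claim that there are $n_0$ and $\rho_1>0$ with the following property. If $n\geq n_0$
and $S\subset K_n$ has diameter $d\leq\rho_1$, then $f(S)$ is covered by sets of diameters
$d_i\leq d$ with $\sum d_i^3\leq d^3/2$.

To prove it, fix a small $s>0$ and $n_0$ with $2^{n_0}s\geq1$. If $U,\cU,\rho_1$ are small,
a pair in $S$ with secant in $\cC_s$ would become vertical after $n_0$ iterates, which is
impossible. So in the exponential chart at any $p\in S$, the set $S$ lies within $Csd$ of
the ball of radius $d$ in $E_p$. Therefore, if $s,U,\cU,\rho_1$ are small, $f(S)$ lies
within $a_3d$ of an ellipsoid with semiaxes $a_id$, the $a_i$ being taken at a nearby point
of $\Gamma$. It is then covered by $Ca_1a_2/a_3^2$ sets of diameter at most $Ca_3d$, where
$C$ depends only on $\dim M$. The sum of the cubes is at most $Ca_1a_2a_3d^3$. The claim
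follows from the choice of $T$.

Let $\mathcal H(S)$ be the infimum of $\sum d_i^3$ over the countable covers of $S$ by sets
of diameters $d_i\leq\rho_1$. Applying the claim repeatedly, and the Lipschitz bound for the
last $n_0$ iterates, we obtain
\begin{equation}\label{content}
\mathcal H(f^n(S))\leq C2^{-n}\mathcal H(S)\qquad\mbox{for all }S\subset K_n .
\end{equation}

Next we displace the stable manifold. Let $t(x)$ be the time elapsed since $|x|=1$, and put
$$
B_\delta=\{0\leq t(x)\leq1,\ |w|,|y|\leq K_0\delta\},\qquad
S_\tau=\{|x|=1,\ w=\tau,\ y=0\}.
$$
Let $\varphi$ be a bump function in $(0,1)$ with integral one. Let $\psi$ be a bump
function in $\{|w|,|y|<1\}$ which equals one on $\{|w|,|y|\leq1/2\}$. For
$|\tau|\leq\delta$ define $Y^\tau$ by adding
$$
-\varphi(t(x))\,\psi\Big(\frac{w}{K_0\delta},\frac{y}{K_0\delta}\Big)\,
e^{(\beta+i\omega_2)t(x)}\,\tau
$$
to the $w$-component of $Y$. This perturbation is supported in $B_\delta$ and has $C^1$
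norm $O(\delta+1/K_0)$. Fix $K_0$ large. The flow of $Y^\tau$ carries $S_\tau$ onto
$\{t(x)=1,\ w=0,\ y=0\}$, so every regular orbit of the stable manifold of $\sigma$ for
$Y^\tau$ meets $S_\tau$.

Call $\tau$ {\em bad} if $C(Y^\tau,U)\neq\{\sigma\}$. In that case some $z_\tau\in S_\tau$
has its $Y^\tau$-orbit in $U$. So the backward $Y$-orbit of $z_\tau$ stays in $U$ either
forever or until it returns to $B_\delta$. Let $\mathcal A$ be the set of the points
$Y_t(z_\tau)\in\Pi$ with $0\leq t\leq1$ and $\tau$ bad.

The points of $\mathcal A$ of the first kind lie in $f^n(K_n)$ for every $n$. By
(\ref{content}) they form a set with $\mathcal H=0$. For a point $q$ of the second kind,
follow its past orbit forward from $B_\delta$, looking at the points $f^{-n}(q)\in K_n$.
By (\ref{graph}), the orbit cannot leave $V$ before one of these points has $|w|\geq1$.
This takes a time of at least $\beta^{-1}\log(1/(K_0\delta))$. Hence $q\in f^n(K_n\cap N)$
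for some $n$, where
$$
N=V\cap\{|x|\leq r_0,\ |w|\leq e^{\beta T}\},\qquad r_0=(K_0\delta)^{\alpha/\beta}.
$$
By (\ref{graph}) again, $K_n\cap N$ is covered by $Cr_0^{-2}$ sets of diameter $Cr_0$.
Summing (\ref{content}) over $n$ we get $\mathcal H(\mathcal A)\leq Cr_0$.

The map $Y_t(z_\tau)\mapsto(\tau,t)\in\C\times[0,1]$ is Lipschitz, uniformly in $\delta$.
So the set of bad parameters has outer area at most $C\delta^{\alpha/\beta}$. Since
$\alpha/\beta>2$, this is less than $\pi\delta^2$ for small $\delta$, and some $\tau$ is
not bad.
\end{proof}

For real leading eigenvalues, and for Theorem B, we need the following consequence of
Hayashi's connecting lemma \cite{ha} and of the connecting lemma for pseudo-orbits
\cite{bc}, in the localized form of \cite{cr} (see \cite{gy} for the setting of flows).

\begin{lemma}\label{connect}
Let $Y$ be $C^1$ generic and let $\Lambda$ be a compact chain transitive set properly
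containing a singularity $\sigma$. For every neighborhood $W$ of $\Lambda$, the field $Y$
is $C^1$ approximated by fields $Z$ having a homoclinic loop of $\sigma_Z$ in $W$.
\end{lemma}

\begin{proposition}\label{real}
If the leading unstable eigenvalue of $\sigma$ is real, then there are neighborhoods $U_0$
of $\Gamma$ and $\cU$ of $X$ such that $C(Y,U_0)=\{\sigma_Y\}$ for a $C^1$ dense set of
$Y\in\cU$.
\end{proposition}

\begin{proof}
Take $U,\cU$ from Lemma \ref{vertical}. The manifold $W^{uu}_{loc}(\sigma)$ divides
$W^u_{loc}(\sigma)$ into two halves, and $\Gamma$ leaves through the interior of one of
them. A compact fundamental domain of the other closed half, which we call negative, is
disjoint from $\Gamma$. After shrinking $U$ and $\cU$, every regular orbit of the closed
negative half leaves $U$, for all fields in $\cU$. Let $U_0$ be a compact neighborhood of
$\Gamma$ in the interior of $U$.

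Let $Y\in\cU$ be generic with $C(Y,U_0)\neq\{\sigma_Y\}$. By Lemma \ref{connect}, a field
$Z$ arbitrarily close to $Y$ has a loop $\Gamma'$ in the interior of $U$. After a further
$C^1$ small perturbation and an adjustment, $Z$ is linear near its singularity $\sigma$.
Use coordinates $(x,w,y)$ as before, now with $w\in\R$ and with negative half
$\{x=0,\ w\leq0\}$.

Two different orbits of $\{x=0,\ w>0\}$ contain points near $\sigma$ with the same $w$.
These points form a vertical pair, so by Lemma \ref{vertical} the two orbits cannot both
stay in $U$. Thus every regular orbit of $W^u(\sigma)$ outside $\Gamma'$ leaves $U$.

Start at a point of $\Gamma'$ in $\{x=0\}$ and iterate $Z_T$ until reaching a point
$z=(x_0,0,0)$. The image of the $y$-space stays in $\cC_1$, so it projects isomorphically
onto the $y$-space at $z$. Hence the orbits of $W^u(\sigma)$ near $\Gamma'$ cut
$\{|x|=|x_0|\}$ in a small disc $D\ni z$ which is a graph over $y$. On $D$ we have
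$|w|\leq C|y|$.

Perturb $Z$ just before this section so as to translate $D$ by $-\tau<0$ in the direction
of $w$. Every point of the new disc has $(w,y)\neq0$, and either $w\leq0$ or
$0<w\leq C|y|$. Since $y$ grows faster than $w$, its orbit leaves the linear box close to
$\{x=0,\ w\leq0\}$, provided $D$ and $\tau$ are small. By compactness it then leaves $U$.
Fix such a $D$. The orbits of $W^u(\sigma)$ that do not reach the interior of $D$ along
$\Gamma'$ form a compact family, and they still leave $U$ for small $\tau$. So no regular
orbit of the new unstable manifold stays in $U$, and the class is trivial.
\end{proof}

\begin{proof}[Proof of Theorem A]
For item (1), make the reductions at the beginning of this section and apply Lemma
\ref{loops}. Fix a flow box around a piece of each $\Gamma_i$ outside $V$. Take these
boxes disjoint from each other, from the remaining loops and from the support of
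$X^\mu-X$. For large $T$ they miss the orbit $\gamma$ of Lemma \ref{neutral} and the half
orbits of Lemma \ref{reach}.

The loop $\Gamma_i$ goes from $(0,b+\bar v)\in W^u(\sigma)$ to
$(a+\bar\xi,0)\in W^s(\sigma)$. By Lemma \ref{reach}, the first point is $O(\kappa)$-close
to $W^{uu}(\gamma)$ and the second is $O(\kappa)$-close to $W^{ss}(\gamma)$. By adjustments
in the three boxes, which tend to zero as $T\to\infty$, we join $W^u(\sigma)$ to
$W^{ss}(\gamma)$ along $\Gamma_1$, $W^{uu}(\gamma)$ to $W^{ss}(\gamma)$ along $\Gamma_2$,
and $W^{uu}(\gamma)$ to $W^s(\sigma)$ along $\Gamma_3$. Proposition \ref{blender} now
applies.

For item (2), up to time reversal either $\sigma$ is a bifocus with $\alpha>2\beta$ or its
leading unstable eigenvalue is real. Density follows from Propositions \ref{dissip} and
\ref{real}. Openness holds because $C(Y,U)$ is upper semicontinuous in $Y$, and $\sigma_Y$
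is the only invariant set in a fixed neighborhood of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Choose countably many open sets $\mathcal V_i\subset\cX^1$, each with a continuation
$\sigma_i(Y)$ of a bifocus with saddle index in $(1/2,2)$, so that every such bifocus of
every field is one of the $\sigma_i(Y)$. Let $\cO_i$ be the interior of the set of
$Y\in\mathcal V_i$ for which the chain class of $\sigma_i(Y)$ contains a periodic orbit.

A generic field $X$ lies outside the nowhere dense sets $\partial\cO_i$, has no singularity
with saddle index $1/2$ or $2$, and satisfies Lemma \ref{connect}. By \cite{bc}, each of
its chain classes containing a periodic orbit is a homoclinic class.

Suppose that the chain class of $\sigma_i(X)$ is nontrivial. By Lemma \ref{connect}, $X$ is
approximated by fields with a homoclinic loop of $\sigma_i$. By item (1) of Theorem A these
fields lie in the closure of $\cO_i$. Hence so does $X$, and therefore $X\in\cO_i$. The
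class thus contains a periodic orbit, and it is a homoclinic class.
\end{proof}

\end{document}
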